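\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{df}{Definition}[section]
\newtheorem{lm}[df]{Lemma}
\newtheorem{pr}[df]{Proposition}
\newtheorem{Th}[df]{Theorem}
\newtheorem{co}[df]{Corollary}
\newtheorem{rem}[df]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\widehat{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Generic existence of $C^\infty$ critical subsolutions in discrete weak KAM theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the regularity of strict critical subsolutions for generic costs. Let $c$ be a semi-concave cost on a compact manifold of any dimension, which is $C^{2,\gamma}$ away from its singularities and satisfies a twist condition. We prove that, for an open and dense set of potentials in the $C^{2,\theta}$ topology, $\theta=\gamma/100$, there is a $C^\infty$ strict critical subsolution and the Aubry set is a single periodic orbit. This is the discrete form of Ma\~n\'e's conjecture in a topology finer than $C^2$. No twist condition is needed if the perturbation may depend on both variables. We also give a density statement on complete non-compact manifolds.
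\end{abstract}

\section*{Introduction}

Let $M$ be a connected complete Riemannian manifold, with distance $d$, and let $c:M\times M\to\R$ be a locally semi-concave cost (with linear modulus). As in \cite{Za10}, we assume:
\begin{enumerate}
\item\label{unif} \textbf{Super-linearity}: $c-kd$ is bounded from below for every $k\ge0$;
\item\label{unifb} \textbf{Boundedness}: $c$ is bounded from above on $\{d\le R\}$ for every $R$.
\end{enumerate}
Both are automatic when $M$ is compact. The critical value $\alpha(c)$ is the least $\alpha$ for which some function $u$ satisfies $u(y)-u(x)\le c(x,y)+\alpha$ on $M\times M$. For $\alpha=\alpha(c)$, such a $u$ is a critical subsolution. It is \emph{strict} if the inequality is strict at every pair where some critical subsolution makes it strict, that is, outside the Aubry set $\widehat{\mathcal A}\subset M\times M$.

Zavidovique \cite{Za10} proved that under two twist conditions there is a $C^{1,1}$ strict critical subsolution. Bernard and Zavidovique \cite{BZ} removed the twist conditions and made the subsolution smooth outside the projected Aubry set. As pointed out in \cite{Za10}, an example from \cite{Be1} shows that $C^{1,1}$ cannot be improved for all costs. It remains to ask what happens for most costs. In continuous time, smooth subsolutions exist when the Aubry set is a hyperbolic periodic orbit \cite{Be2}, and Ma\~n\'e's conjecture \cite{Mane} predicts that this is the case after adding a generic potential. After the works \cite{FR,CFR,Co24,DST1}, the conjecture was proved in the $C^2$ topology by Du, Su and Thieullen \cite{DST2}, for Tonelli Lagrangians and for twist maps of $\mathbb T^d\times\R^d$. We know of no result in a finer topology which holds in every dimension without an assumption on the Aubry set. The purpose of this paper is to prove one in the discrete setting.

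Fix $\gamma\in(0,1]$ and let $\Omega\subset M\times M$ be the open set of points near which $c$ is $C^{2,\gamma}$. We use two hypotheses.
\begin{itemize}
\item[(R)] \textbf{Regularity}: $\Omega$ contains every point at which $c$ is touched from below by a $C^2$ function.
\item[(T)] \textbf{Twist}: for every $x$, the map $y\mapsto\partial_xc(x,y)$ is an injective immersion on $\{y,\ (x,y)\in\Omega\}$.
\end{itemize}
Both hold for the costs coming from smooth twist maps and from smooth Tonelli Lagrangians (section \ref{example}).

For a periodic sequence $O=(x_i)_{i\in\Z/m\Z}$, let $\OO$ be the set of pairs $(x_i,x_{i+1})$. When $M$ is compact, we call a cost $c$ \emph{nondegenerate} if there are such a sequence with distinct points, a function $u\in C^\infty(M)$ and $\kappa>0$ such that
\begin{equation}\label{nondeg}
c(x,y)+\alpha(c)+u(x)-u(y)\ \ge\ \kappa\, d\big((x,y),\OO\big)^2,
\end{equation}
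with equality on $\OO$. Summing along $O$ shows that no critical subsolution is strict at a point of $\OO$. Hence $\widehat{\mathcal A}=\OO$, and $u$ is a $C^\infty$ strict critical subsolution.

\begin{Th}\label{main}
Let $M$ be compact, let $c$ satisfy {\rm(R)} and set $\theta=\gamma/100$. Assume that
\begin{itemize}
\item[(a)] either $c$ satisfies {\rm(T)} and $\PP$ is the space of potentials $W(x,y)=V(x)$, $V\in C^\infty(M)$,
\item[(b)] or $\PP=C^\infty(M\times M)$.
\end{itemize}
Then the set of $W\in\PP$ such that $c+W$ is nondegenerate is open for the $C^2$ topology and dense for the $C^{2,\theta}$ topology.
\end{Th}

\begin{Th}\label{noncompact}
Let $M$ be complete and let $c$ satisfy \ref{unif}, \ref{unifb}, {\rm(R)} and {\rm(T)}. Every neighborhood of $0$ for the Whitney $C^{2,\theta}$ topology contains a smooth potential $V$ such that $c(x,y)+V(x)$ has a $C^\infty$ strict critical subsolution, and an Aubry set which is empty or a single periodic orbit.
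\end{Th}

The exponent does not depend on the dimension, and we have not tried to optimize it. We do not prove density in the $C^\infty$ topology, which is the full conjecture. Neither do we treat potentials acting in continuous time.

The proof studies the least period $N(a)$ of a closed chain of action at most $a$. If no small perturbation has a periodic minimizer, then $N$ doubles whenever $a$ is raised to the power $1+2\theta$, while $N(a)\le a^{-5\theta}$. We then perturb twice. After the first perturbation, the itinerary of a minimizer through a family of balls determines its position with exponential accuracy. After the second, an entropy estimate shows that there are few likely itineraries. Together they produce a short closed chain whose action is too small for the doubling property.

Several ideas come from earlier work. Comparing the action of a periodic orbit with the distance between its points, and cutting it at a close return, are taken from ergodic optimization \cite{YH,Co16,HLMXZ}; see also \cite{Co24}. Bounding entropy in the absence of short cycles goes back to \cite{BQ}. The principle that nearly optimal orbits typically have the same statistics is used in \cite{HKL}. We obtain it by a variational argument of Borwein--Preiss type \cite{BP}. Section \ref{smooth} is a discrete counterpart of \cite{CI,Be2}.

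The plan is the following:
\begin{itemize}
\item section \ref{known} fixes the vocabulary, and section \ref{chains} contains three lemmas on almost calibrated chains,
\item section \ref{example} checks (R) and (T) on the usual examples,
\item section \ref{periodic}, the core of the paper, produces a periodic minimizer,
\item section \ref{smooth} builds the smooth subsolution and proves Theorem \ref{main},
\item section \ref{open} deduces Theorem \ref{noncompact}.
\end{itemize}

\section{Known results}\label{known}

Until section \ref{open}, $M$ is compact. A \emph{closed measure} is a probability measure on $M\times M$ with equal marginals. We use two standard facts (see \cite{Za12,Za23}). Every continuous cost $c'$ has a continuous critical subsolution $u$, and
$$\alpha(c')=-\min\Big\{\int c'\,d\nu,\ \nu\text{ closed}\Big\}.$$

Having chosen $u$, we call
$$g(x,y)=c'(x,y)+\alpha(c')+u(x)-u(y)\ge0$$
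the \emph{defect} of $c'$. The defect of a chain $(x_0,\dots,x_n)$ is $\sum_{i<n} g(x_i,x_{i+1})$. If $x_n=x_0$, the chain is \emph{closed}, of period $n$. Its defect then does not depend on $u$ and is called its \emph{action}. Its empirical measure $\frac1n\sum_{i<n}\delta_{(x_i,x_{i+1})}$ is closed. A chain of zero defect minimizes $\sum(c'+\alpha(c'))$ among the chains of any length with the same endpoints.

Every closed measure is the law of $(y_0,y_1)$ for a stationary Markov process $(y_i)_{i\in\Z}$. If the measure is minimizing, we speak of a \emph{minimizing process}. Almost every realization then has zero defect, and we only consider such realizations. We will use the pigeonhole principle in this form: an event of probability at least $1/n$ meets one of its shifts by $1,\dots,n$ with positive probability.

Finally, let $P\ge0$ be continuous on $M\times M$. Then
\begin{equation}\label{compare}
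b:=\alpha(c')-\alpha(c'+P)=\min_{\nu\text{ closed}}\int(g+P)\,d\nu\ \ge0 .
\end{equation}
The defect of $c'+P$ is $g+P-b$, up to a term of the form $v(x)-v(y)$. A minimizing process of $c'+P$ satisfies $\mathbb E\,(g+P)(y_0,y_1)=b$.

\section{Chains of small defect}\label{chains}

From now on $c$ satisfies (R), and $\|\cdot\|$ is the $C^{2,\theta}$ norm. A cost $c+W$, $W\in\PP$, is \emph{admissible} if $\|W\|\le\delta_*$, where $\delta_*\le1$ is fixed in Lemma \ref{regular}. The letter $C$ denotes constants which are uniform over admissible costs and over the choice of their subsolutions.

\begin{lm}\label{move}
There is $\Lambda$ such that, for every admissible cost and all $x_-,x_+\in M$, the function $F=g(x_-,\cdot)+g(\cdot,x_+)$ satisfies $|dF|\le2\Lambda\sqrt F$ wherever it is differentiable. In particular $\sqrt F$ is $\Lambda$-Lipschitz.
\end{lm}

\begin{proof}
The subsolution cancels in $F$ up to a constant, so $F$ is uniformly semi-concave and uniformly Lipschitz. For $\Lambda$ large we may thus take $v=-\nabla F(x)/2\Lambda^2$ in the inequality $0\le F(\exp_xv)\le F(x)+d_xF(v)+\Lambda^2|v|^2$.
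\end{proof}

Thus \emph{moving an interior point of a chain by a distance $r$ increases the square root of its defect by at most $\Lambda r$}. Two cases will be used often.
\begin{itemize}
\item \emph{Cutting.} Suppose a closed chain of action $a$ has two points, with different indices, at distance at most $r$. Moving one onto the other splits it into two closed chains. Their periods add up to the original one, and their total action is at most $(\sqrt a+\Lambda r)^2$.
\item \emph{Closing.} If $(y_i)_{i\in\Z}$ has zero defect and $i<j$, the closed chain $(y_i,\dots,y_{j-1},y_i)$ has action at most $\Lambda^2d(y_i,y_j)^2$.
\end{itemize}

\begin{df}\rm
For $a>0$, let $N_{c'}(a)$ be the least period of a closed chain whose action for $c'$ is at most $a$. It is a non-increasing function of $a$, and it is finite by closing.
\end{df}

\begin{lm}\label{regular}
There are $\delta_*,\eta,r_0>0$ and a compact set $Z\subset\Omega$ such that, if a chain $(x_{-1},x_0,x_1,x_2)$ has defect at most $\eta$ for an admissible cost, then $B(x_0,r_0)\times B(x_1,r_0)\subset Z$. If {\rm(T)} holds, then moreover
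\begin{equation}\label{twist}
d(y,y')\le C\,|\partial_xc(x,y)-\partial_xc(x,y')|\quad\text{for }(x,y),(x,y')\in Z.
\end{equation}
\end{lm}

\begin{proof}
Let $Z_0$ be the compact set of middle pairs $(x_0,x_1)$ of the four-point chains which minimize $\sum c$ with fixed endpoints. For such a chain,
$$c(x,y)\ge\text{const}-c(x_{-1},x)-c(y,x_2),$$
with equality at $(x_0,x_1)$. A semi-concave function is touched from above by a $C^2$ function at every point, so (R) gives $Z_0\subset\Omega$. Let $Z\subset\Omega$ be a compact neighborhood of $Z_0$. A chain of defect at most $\eta$ for $c+W$ minimizes $\sum c$ up to $\eta+6\sup|W|$. The first claim follows by compactness.

If \eqref{twist} failed along a sequence, injectivity would force $y$ and $y'$ to have the same limit. This contradicts the immersion property.
\end{proof}

The third lemma says that a small amount of added convexity makes nearby extremals approach each other exponentially fast.

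\begin{lm}\label{coal}
There is $K\ge4$ with the following property. Let $c'$ be admissible, and let $\sigma=\theta$, or $\sigma=\gamma$ if $c'=c$. Given $0<\eps\le1$ and an integer $k\ge1$, set
$$s=(\eps/K)^{1/\sigma},\qquad\ell=\lceil K\eps^{-1/2}\rceil .$$
For $|i|\le(k+2)\ell$, let $B_i$ be a ball of radius at most $s$. Let $V$ be a smooth potential whose Hessian on $B_i$, in normal coordinates at the center, is at least $\eps$. Let $y_i,y_i'\in B_i$ be two chains which are critical points, with fixed endpoints, for the cost $c'(x,y)+V(x)$. Assume that every piece of $y$ with at most $5\ell$ steps has $c'$-defect at most $\eps s^2/K$. Then
$$d(y_0,y_0')^2\le K\ell\,2^{-k}.$$
\end{lm}

\begin{proof}
We read the $i$-th point in the normal coordinates of $B_i$, and we write $S(z)=\sum c'(z_i,z_{i+1})$. If $K$ is large, Lemma \ref{regular} shows that for $|i|\le(k+1)\ell$ the $i$-th term has $C^{2,\sigma}$ norm at most $C$ on the product of the balls of radius $2s$.

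Let $\zeta$ be supported in an interval of fewer than $4\ell$ indices, all with $|i|<(k+1)\ell$. Write $|\zeta|$ for its $\ell^2$ norm, and assume $|\zeta|=s$. Defects are non-negative, so $S(y\pm\zeta)\ge S(y)-\eps s^2/K$. Adding these two inequalities and using Taylor's formula,
$$D^2S(y)(\zeta,\zeta)\ge-(2\eps/K+Cs^\sigma)|\zeta|^2 .$$
By homogeneity this holds whatever the norm of $\zeta$. With a larger $C$, it holds at every point of $\prod B_i$. Since $s^\sigma=\eps/K$, the constant is at most $\eps/2$ for $K$ large.

Let $J$ be the mean of the Hessian of $S(z)+\sum V(z_i)$ on the segment $[y,y']$. It is symmetric and block tridiagonal, with $|J_{i,i+1}|\le C$. We have $\langle\zeta,J\zeta\rangle\ge\frac\eps2|\zeta|^2$ for $\zeta$ as above. The difference $\xi=y'-y$ solves $J\xi=0$ at interior indices. Hence, for scalar weights $w_i$ supported like $\zeta$,
$$\langle w\xi,Jw\xi\rangle=-\sum_i(w_i-w_{i+1})^2\langle\xi_i,J_{i,i+1}\xi_{i+1}\rangle .$$
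For $|j|<k$, take $w_i=1$ if $|i-j\ell|\le\ell$, $w_i=0$ if $|i-j\ell|\ge2\ell$, and $w$ affine in between. With $D_j=\sum_{|i-j\ell|\le\ell}|\xi_i|^2$ we get
$$\tfrac\eps2D_j\le C\ell^{-2}(D_{j-1}+D_{j+1}).$$
For $K$ large, this gives $D_j\le\frac12\max(D_{j-1},D_{j+1})$. Therefore $D_0\le2^{-k}(2\ell+1)4s^2$, which proves the lemma.
\end{proof}

\section{Examples: twist maps and Tonelli Lagrangians}\label{example}

Any cost of class $C^{2,\gamma}$ satisfies (R), so case (b) of Theorem \ref{main} applies to it.

Next, let $\tilde c$ be a super-linear $C^{2,\gamma}$ cost on a Galois cover of $M$. Assume it is invariant under the diagonal action of deck transformations, and that each map $\tilde y\mapsto\partial_x\tilde c(\tilde x,\tilde y)$ is an injective immersion. Generating functions of twist maps of $\mathbb T^d\times\R^d$ are the main example. Let $c(x,y)$ be the minimum of $\tilde c(\tilde x,\cdot)$ over the lifts of $y$, as in \cite{Za10}. Locally, $c$ is a minimum of finitely many branches. Where it is touched from below, all the minimizing branches have the same derivative in $x$. So there is only one, and $c$ agrees with it nearby. Both (R) and (T) follow.

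Finally, let $c_L$ be the time-one action of a smooth time-periodic Tonelli Lagrangian. Where $c_L$ is touched from below, it is differentiable, so the minimizing curve is unique \cite{Za10}. Moreover the second variation satisfies $q(Y)\ge-C|Y(1)|^2$ for vector fields with $Y(0)=0$. Let $Y_0$ be a Jacobi field vanishing at both ends. Applying this bound to $Y_0+sY$ with $s\to0$ gives $q(Y_0,Y)=0$ for all such $Y$, whence $\dot Y_0(1)=0$ and $Y_0=0$. The endpoints are thus not conjugate, and $c_L$ is smooth nearby. This is (R). On $\Omega$, the point $y$ is the projection of the image of $(x,-\partial_xc_L(x,y))$ by the time-one map. This is a smooth left inverse, which gives (T).

\section{Existence of periodic minimizers}\label{periodic}

\begin{Th}\label{closing}
Under the hypotheses of Theorem \ref{main}, there are $W\in\PP$ with $\|W\|$ arbitrarily small such that $c+W$ has a closed chain of zero action.
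\end{Th}

We argue by contradiction. Throughout this section we fix $0<\delta\le\delta_*/3$ such that
\begin{itemize}
\item[(H)] if $W\in\PP$ and $\|W\|\le3\delta$, every closed chain has positive action for $c+W$.
\end{itemize}
Constants and smallness thresholds may now depend on $\delta$, but not on $W$.

\subsection{Bounds on the periods}

Let $O$ be a finite set which is $r$-separated, with $r$ small. Set $\Phi=r^2f(d(\cdot,O)/r)$, where $f$ is a fixed smooth non-decreasing function on $[0,\infty)$, equal to $t^2$ for $t\le1/4$ and constant for $t\ge1/3$. Then $\Phi=d(\cdot,O)^2$ on the $r/4$-neighborhood of $O$, and $\Phi\ge r^2/16$ elsewhere. Its $C^j$ norm is at most $Cr^{2-j}$ for $j\le3$, so $\|\Phi\|\le Cr^{-\theta}$. In this subsection, $\eps=r^\theta/C_0$, where the constant $C_0\ge1$ is large enough for the perturbations below to have norm at most $\delta$.

\begin{pr}\label{gap}
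Let $\|W\|\le2\delta$ and let $r$ be small. A closed chain whose points are $r$-separated has action larger than $r^{2+3\theta}$ for $c'=c+W$.
\end{pr}

\begin{proof}
Assume that $O=(x_k)_{k\in\Z/m\Z}$ is $r$-separated and has action at most $A=r^{2+3\theta}$. In case (a), set $P(x,y)=\eps\Phi(x)$. In case (b), set
$$P(x,y)=\eps\Phi(x)+\eps r^2\Big(1-\sum_k\chi_k(x)\chi_{k+1}(y)\Big),$$
where $\chi_k$ is a standard cut-off function, equal to $1$ on $B(x_k,r/4)$ and supported in $B(x_k,r/3)$. Let $g$ be the defect of $c'$. In \eqref{compare} we have $b\le A$, because $P$ vanishes on $\OO$. Let $s$ and $\ell$ be as in Lemma \ref{coal}, with $\sigma=\theta$. Note that $s$ is a fixed multiple of $r$, and $s\le r/4$.

Let $(y_n)$ be a minimizing process of $c'+P$. Call $n$ a \emph{near time} if $\eps\Phi(y_n)\le2A$. Then $d(y_n,O)^2\le2A/\eps$. Time $0$ is near with probability at least $1/2$. By Poincar\'e recurrence, we can fix a realization whose near times are unbounded in both directions. Write $e_n=(g+P)(y_n,y_{n+1})$.

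Let $i<j$ be near times, with $y_i$ close to $x_k$ and $y_j$ close to $x_l$, where $k+2\le l\le k+m+1$. Consider the chain $(y_i,x_{k+1},\dots,x_{l-1},y_j)$. It is obtained from $(x_{k-1},\dots,x_{l+1})$, whose defect is at most $4A$, by moving two points and dropping the ends. So its defect is at most $CA/\eps$, and the sum of $P$ along it is at most $2A$. By minimality of $y$,
$$\sum_{i\le n<j}(e_n-b)\le CA/\eps .$$
Now $e_n-b\ge e_n/2$ if $n$ is not near, and $e_n-b\ge e_n/2-A$ in any case. Any interval $I$ of at most $5\ell$ times is contained in such an interval $[i,j)$ with at most $5\ell+1$ near times. Since $\ell\le C/\eps$, we obtain
\begin{equation}\label{window}
\sum_{n\in I}e_n\le CA/\eps\le Cr^{2+2\theta}.
\end{equation}
For small $r$ this is less than $\eps s^2/K$, which is of order $r^{2+\theta}$. It also shows that each $y_n$ is within $\rho=Cr^{1+\theta/2}<s$ of a point $x_{k(n)}$.

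We claim that $k(n+1)=k(n)+1$. In case (b), any other transition gives $e_n\ge\eps r^2$, which contradicts \eqref{window}. In case (a), write $k=k(n)$ and
$$F_1=g(x_{k-1},\cdot)+g(\cdot,y_{n+1}),\qquad F_2=g(x_{k-1},\cdot)+g(\cdot,x_{k+1}).$$
Lemma \ref{move} gives $F_2(y_n)\le C\rho^2$, and then $F_1(y_n)\le F_2(y_n)+e_n\le C\rho^2$. By Lemma \ref{regular}, the three pairs involved lie in $Z$, so both functions are differentiable at $y_n$. By Lemma \ref{move}, their differentials have norm at most $C\rho$. The difference of these differentials is $\partial_xc(y_n,y_{n+1})-\partial_xc(y_n,x_{k+1})$. Hence $d(y_{n+1},x_{k+1})\le C\rho$ by \eqref{twist}, which proves the claim.

The chains $(y_n)$ and $(y_{n+m})$ thus visit the same balls $B(x_{k(n)},s)$. Near their consecutive pairs, $P=\eps\Phi(x)$, so both are critical for $c'+\eps\Phi$. Lemma \ref{coal} applies around any time and on arbitrarily long intervals, and gives $y_{n+m}=y_n$. We have found a closed chain of zero action for $c+W+P$, contradicting (H).
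\end{proof}

\begin{co}\label{double}
If $\|W\|\le2\delta$ and $a$ is small, then $N=N_{c+W}$ satisfies
$$N(a^{1+2\theta})\ge2N(a)\qquad\text{and}\qquad N(a)\ge C^{-1}\big(\log(1/a)\big)^{30}.$$
\end{co}

\begin{proof}
Suppose a closed chain has action at most $a^{1+2\theta}$ and period less than $2N(a)$. Set $r=\sqrt a/2\Lambda$. If the chain were not $r$-separated, cutting would give a closed chain of action at most $a$ and period less than $N(a)$. So it is $r$-separated. As $a^{1+2\theta}\le r^{2+3\theta}$ for small $a$, this contradicts Proposition \ref{gap}. The second inequality follows by iterating the first, since $\log2/\log(1+2\theta)\ge30$.
\end{proof}

\begin{pr}\label{short}
If $\|W\|\le\delta$ and $a$ is small, then $N_{c+W}(a)\le a^{-5\theta}$.
\end{pr}

\begin{proof}
Let $c'=c+W$ and $m=N_{c'}(a)$, and suppose that $m>a^{-5\theta}$. Let $O$ be a closed chain of period $m$ and action at most $a$. It is $r$-separated for $r=\sqrt a/3\Lambda$. Otherwise, cutting would give two shorter closed chains of total action at most $16a/9<2a$.

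Set $c''=c'+\eps\Phi$, so that $b\le a/m$ in \eqref{compare}. A closed chain of period at most $m/2$ has $c'$-action larger than $a$, hence $c''$-action larger than $a-bm/2\ge a/2$. So $N_{c''}(a/2)>m/2$. Applying Corollary \ref{double} twice,
\begin{equation}\label{lower}
N_{c''}\big((a/2)^{(1+2\theta)^2}\big)>2m .
\end{equation}

On the other hand, a minimizing process of $c''$ satisfies $\Phi(y_0)\le2a/\eps m$ with probability at least $1/2$. We have $2a/\eps m\le Ca^{1+9\theta/2}<r^2/16$. So one of the $m$ balls of radius $(2a/\eps m)^{1/2}$ centered on $O$ contains $y_0$ with probability at least $1/2m$. Some realization returns to this ball within $2m$ steps, and closing gives
$$N_{c''}(Ca^{1+9\theta/2})\le2m .$$
Since $(1+2\theta)^2<1+9\theta/2$, this contradicts \eqref{lower} for small $a$.
\end{proof}

\subsection{Two perturbations}

We now introduce a parameter $\tau\to0$. All the assertions below hold for $\tau$ small enough. Set
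$$\eps=\tau^2,\qquad\rho=\tau^{1+2/\gamma},\qquad h=\rho^{2+2\theta}.$$
Let $s=(\eps/K)^{1/\gamma}$ and $\ell=\lceil K/\tau\rceil$ be as in Lemma \ref{coal}. Since $\theta=\gamma/100$, we have $\rho^{2\theta}\ge\tau^{0.06}$ and $(\eps\rho^2)^{-5\theta}\le\tau^{-0.4}$. By Proposition \ref{short}, the cost $c$ has a closed chain $O$ of action at most $\eps\rho^2$ and period $m\le\tau^{-0.4}$. Note that
\begin{equation}\label{sizes}
2m\rho\le s,\qquad h\le\eps s^2/K,\qquad\eps m^2\rho^2\le h\,\tau^{1.14}.
\end{equation}

\paragraph{Convex wells.}
Start with the closed balls of radius $2\rho$ centered on $O$. As long as two balls meet, replace them by a ball which contains both and whose radius is the sum of their radii. We end with at most $m$ disjoint balls $\overline B(p_j,R_j)$, with $2\rho\le R_j\le2m\rho$. Each point of $O$ is within $R_j-2\rho$ of some $p_j$.

Fix smooth functions $\varphi,\psi:\R\to[0,1]$ as follows. The function $\varphi$ is non-decreasing, zero on $(-\infty,0]$, convex on $(-\infty,1/2]$ and equal to $1$ on $[1,\infty)$, with $\varphi(1/2)=1/4$. The function $\psi$ equals $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$. On $\overline B(p_j,R_j)$ define
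$$V_1(x)=h\,\varphi(v)+\eps\,d(x,p_j)^2\,\psi(v),\qquad v=\frac{d(x,p_j)-R_j+\rho}\rho,$$
and set $V_1=h$ outside these balls. By \eqref{sizes}, the $C^i$ norm of $V_1$ is at most $Ch\rho^{-i}$ for $i\le3$, so $\|V_1\|\le C\rho^\theta$.

We call $B_j=B(p_j,R_j-\rho/2)$ the \emph{wells}. They are at distance at least $\rho$ from each other. On $B_j$, the Hessian of $V_1$ in normal coordinates is at least $2\eps$. Outside the wells, $V_1\ge h/4$. On $O$, we have $V_1\le4\eps m^2\rho^2$. If $g$ is the defect of $c$, the empirical measure of $O$ therefore gives
\begin{equation}\label{mean}
\min_{\nu\text{ closed}}\int(g+V_1)\,d\nu\le5h\,\tau^{1.14}.
\end{equation}

\paragraph{Fixing the statistics.}
We use two much smaller scales,
$$r=\exp(-\tau^{-1/12}),\qquad r'=r^{1/10}.$$
For $\lambda\in\{r,r'\}$, let $(\chi^\lambda_j)_j$ be a smooth partition of unity on $M$. We choose it with supports of diameter at most $\lambda$, overlap at most $C$, and $C^3$ norms at most $C\lambda^{-3}$. For a signed measure $\nu$ on $M\times M$, set
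$$Q(\nu)=\sum_{\lambda\in\{r,r'\}}\lambda^4\sum_j\Big(\int\chi_j^\lambda(x)\,d\nu\Big)^2 .$$
Let $\mu$ minimize $\int(c+V_1)\,d\nu-Q(\nu)$ on the compact set of closed measures. Define
$$V_2=-2\sum_{\lambda\in\{r,r'\}}\lambda^4\sum_j\Big(\int\chi_j^\lambda(x)\,d\mu\Big)\chi_j^\lambda,\qquad c_2=c+V_1+V_2 .$$
The $C^3$ norm of $V_2$ is at most $Cr'$, which is smaller than any power of $\tau$. In particular $\|V_1+V_2\|\le\delta$, so Corollary \ref{double} and Proposition \ref{short} apply to $N:=N_{c_2}$.

Since $Q(\nu)-Q(\mu)=Q(\nu-\mu)-\int V_2\,d(\nu-\mu)$, the choice of $\mu$ gives
$$\int c_2\,d\nu-\int c_2\,d\mu\ge Q(\nu-\mu)\qquad\text{for every closed }\nu .$$
So $\mu$ is minimizing for $c_2$. Moreover, if $\nu$ is the empirical measure of a closed chain of period $p$ and $c_2$-action $a$, then
\begin{equation}\label{growth}
Q(\nu-\mu)\le a/p .
\end{equation}
From now on, $(y_i)$ is the minimizing process associated with $\mu$.

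\subsection{Counting itineraries}

Set $k=\lfloor\tau^{-1/10}\rfloor$ and $t=2(k+2)\ell$, so that $t\le C\tau^{-1.1}$. A \emph{block} is a piece of $y$ with $t$ steps. It is \emph{good} if its $c$-defect plus the sum of $V_1$ over its points is less than $h/4$. All the points of a good block lie in wells, and the sequence of these wells is its \emph{itinerary}. The \emph{label} of a block is its itinerary if it is good, and the word ``bad'' otherwise.

\begin{lm}\label{blocks}
A block is good with probability at least $3/4$. The midpoints $z,z'$ of two good blocks with the same itinerary satisfy $d(z,z')^2\le K\ell2^{-k}$.
\end{lm}

\begin{proof}
The measure $\mu$ minimizes $\int(g+V_1+V_2)\,d\nu$. So \eqref{mean} gives $\int(g+V_1)\,d\mu\le6h\tau^{1.14}$. By Markov's inequality, a block is bad with probability at most $Ct\tau^{1.14}\le C\tau^{0.04}$. The second statement is Lemma \ref{coal} with $c'=c$ and $V=V_1+V_2$; its hypotheses follow from \eqref{sizes}.
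\end{proof}

Let $X$ be a closed chain of $c_2$-action at most $r^5$ and period $n=N(r^5)$. By Proposition \ref{short}, $n\le r^{-1/4}$. Set $q=\lceil\log_2(n+1)\rceil$ and $T=qt$. Then $q\le C\tau^{-1/12}$ and $T\le C\tau^{-1.2}$.

\begin{lm}\label{concentr}
We have $\mathbb P\big(d(y_0,X)>r\big)\le Cr^{1/2}$.
\end{lm}

\begin{proof}
Let $\chi$ be the sum of those $\chi^r_j$ which do not vanish identically on $X$. There are at most $Cn$ of them. The function $\chi$ equals $1$ on $X$ and $0$ at distance larger than $r$ from $X$. Let $\nu$ be the empirical measure of $X$. The probability to be estimated is at most $\int\chi\,d(\nu-\mu)$. By the Cauchy--Schwarz inequality and \eqref{growth}, this is at most $(Cn\cdot r^{-4}\cdot r^5/n)^{1/2}$.
\end{proof}

\begin{lm}\label{unique}
Let $(z_i)_{0\le i\le T}$ and $(z_i')_{0\le i\le T}$ be chains of $c_2$-defect at most $r$, with $z_0=z_0'\in X$ and $z_T=z_T'\in X$. Then $d(z_i,z_i')\le r'$ for all $i$.
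\end{lm}

\begin{proof}
Complete both chains by the same arc of $X$. We get two closed chains of period $p\le T+n\le2r^{-1/4}$ and action at most $2r$. By \eqref{growth}, their empirical measures satisfy $Q(\nu-\nu')\le8r/p$.

Suppose that an interior point $z_i$ is at distance larger than $r'$ from all the interior points of $z'$. Some $\chi_j^{r'}$ is at least $1/C$ at $z_i$, and it vanishes at all these points. Hence $Q(\nu-\nu')\ge r'^4/Cp^2$. This gives $r^{2/5}\le Crp\le Cr^{3/4}$, which is false. There is thus a map $\pi$ from $\{1,\dots,T-1\}$ to itself such that $d(z_i,z'_{\pi(i)})\le r'$.

Suppose that $i<j$ and $\pi(i)\ge\pi(j)$. Move $z_i$ to $z'_{\pi(i)}$ and $z_j$ to $z'_{\pi(j)}$. Follow the modified chain from index $i$ to index $j$, and then $z'$ from $\pi(j)$ to $\pi(i)$. This is a closed chain of period at most $2T$ and action at most $Cr'^2$. But Corollary \ref{double} gives $N(Cr'^2)\ge C^{-1}\tau^{-30/12}>2T$. So $\pi$ is strictly increasing, hence it is the identity.
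\end{proof}

\begin{pr}\label{likely}
There is an itinerary which is the label of $(y_0,\dots,y_t)$ with probability at least $1/(2^{20}n)$.
\end{pr}

\begin{proof}
Let $\pi_X(x)$ be a point of $X$ nearest to $x$, chosen measurably, if $d(x,X)\le r$. Let $\pi_X(x)=*$ otherwise. Let $\om$ be the label of $(y_0,\dots,y_t)$. Consider the finite Markov chain
$$\xi_0,\ (\om_1,\xi_1),\ \dots,\ (\om_q,\xi_q)$$
defined as follows. The variable $\xi_0$ has the law of $\pi_X(y_0)$. Given the past, $(\om_i,\xi_i)$ has the law of $(\om,\pi_X(y_t))$ conditioned on $\pi_X(y_0)=\xi_{i-1}$. By stationarity, each $\xi_i$ has the law of $\pi_X(y_0)$. Writing $H$ for the Shannon entropy, the chain rule and the Markov property give
\begin{equation}\label{entropy}
H(\om_1,\dots,\om_q)\ge\sum_{i=1}^qH(\om_i\mid\xi_{i-1})=q\,H\big(\om\mid\pi_X(y_0)\big).
\end{equation}

Consider a trajectory of positive probability in which $*$ does not occur. For each $i$, choose a block of some realization of $y$ which produces $(\xi_{i-1},\om_i,\xi_i)$, and replace its endpoints by $\xi_{i-1}$ and $\xi_i$. Concatenating these blocks, we get a chain with $T$ steps from $\xi_0$ to $\xi_q$. By Lemma \ref{move}, its $c_2$-defect is at most $2q\Lambda^2r^2\le r$.

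Now take two such trajectories with the same $\xi_0$ and $\xi_q$. By Lemma \ref{unique}, their $i$-th blocks are pointwise within $r'+2r<\rho$ of each other. If both blocks are good, they therefore have the same itinerary. So once $\xi_0$ and $\xi_q$ are given, each $\om_i$ takes at most two values. In the absence of $*$, the sequence $(\om_1,\dots,\om_q)$ thus takes at most $n^22^q\le8^q$ values.

By Lemma \ref{concentr}, the symbol $*$ occurs with probability at most $Cqr^{1/2}$. There are at most $(m+1)^{t+1}$ labels in all. Hence
$$H(\om_1,\dots,\om_q)\le\log2+q\log8+Cq^2r^{1/2}(t+1)\log(m+1)\le3q .$$
With \eqref{entropy}, we obtain $H(\om\mid\pi_X(y_0))\le3$.

By Markov's inequality, with probability at least $3/4$ the label $\om$ has conditional probability at least $\exp(-12)$ given $\pi_X(y_0)$. At most $(n+1)\exp(12)$ labels can arise in this way. By Lemma \ref{blocks}, the itineraries among them have total probability at least $1/2$. The result follows, since $4\exp(12)<2^{20}$.
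\end{proof}

\begin{proof}[Proof of Theorem \ref{closing}]
By Proposition \ref{likely} and the pigeonhole principle, some realization of $y$ contains two good blocks with the same itinerary, shifted by at least $1$ and at most $2^{20}n$ steps. We close the chain between their midpoints. By Lemma \ref{blocks},
$$N\big(\Lambda^2K\ell2^{-k}\big)\le2^{20}n .$$
Now $k$ is of order $\tau^{-1/10}$, whereas $\log(1/r)=\tau^{-1/12}$. So for small $\tau$ we have $\Lambda^2K\ell2^{-k}\le(r^5)^{(1+2\theta)^{21}}$. Applying Corollary \ref{double} $21$ times,
$$N\big(\Lambda^2K\ell2^{-k}\big)\ge2^{21}N(r^5)=2^{21}n .$$
This contradiction shows that (H) is false.
\end{proof}

\section{Existence of $C^\infty$ critical subsolutions}\label{smooth}

\begin{pr}\label{smoothing}
Assume that $c$ satisfies {\rm(R)} and has a closed chain of zero action. Let $O=(x_i)_{i\in\Z/m\Z}$ be one of least period. Let $\Phi$ be smooth, equal to $d(\cdot,O)^2$ near $O$, and positive outside $O$. Then $c(x,y)+\eps\Phi(x)$ is nondegenerate for every $\eps>0$.
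\end{pr}

\begin{proof}
The critical value is unchanged by \eqref{compare}. Let $u$ be a continuous critical subsolution of $c$, with defect $g$. Since $m$ is minimal, the points $x_i$ are distinct, and $g(x_i,x_j)=0$ only when $j=i+1$. So the function
$$g(x,y)+\tfrac\eps2\big(\Phi(x)+\Phi(y)\big)$$
vanishes exactly on $\OO$.

We use normal coordinates at each $x_i$, and write $c_i(\xi,\zeta)$ for $c$ near $(x_i,x_{i+1})$. It is $C^2$ by Lemma \ref{regular}. Near $x_i$, the subsolution inequalities give
$$c_i(0,0)-c_i(\xi,0)\le u(\xi)-u(x_i)\le c_{i-1}(0,\xi)-c_{i-1}(0,0).$$
Hence $u(\xi)=u(x_i)+p_i\cdot\xi+O(|\xi|^2)$, where $p_i=\partial_yc_{i-1}(0,0)=-\partial_xc_i(0,0)$.

Let $q_i$ be the quadratic term in the Taylor expansion of $c_i$. As $O$ is minimizing, $\sum_{j\in\Z}q_j(\xi_j,\xi_{j+1})\ge0$ for every finitely supported sequence. Set
$$\beta_i(\xi)=\inf\Big\{\sum_{j<i}q_j(\xi_j,\xi_{j+1}),\ (\xi_j)\text{ finitely supported},\ \xi_i=\xi\Big\}.$$
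This is at least $-q_i(\xi,0)$. It is a quadratic form, being a finite decreasing limit of partial minima of quadratic forms. It is $m$-periodic in $i$, and $\beta_{i+1}(\zeta)\le\beta_i(\xi)+q_i(\xi,\zeta)$. Define $f(\xi)=u(x_i)+p_i\cdot\xi+\beta_i(\xi)$ near $x_i$. Denote by $g_v$ the expression $c(x,y)+\alpha(c)+v(x)-v(y)$. Near $\OO$ we then have
$$g_f(\xi,\zeta)\ge-o(|\xi|^2+|\zeta|^2),\qquad|f-u|(\xi)\le C|\xi|^2 .$$

We glue $f$ to $u$ with a logarithmic cut-off. Let $\chi_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. For small $\lambda>0$, set $\chi=\chi_0(\lambda\log d(\cdot,O))$ and $v=u+\chi\,(f-u)$. Near $\OO$, if $|\xi|\le|\zeta|$, we write
$$g_v=(1-\chi(\zeta))\,g+\chi(\zeta)\,g_f+(\chi(\xi)-\chi(\zeta))\,(f-u)(\xi).$$
The last term is bounded in absolute value by $C\lambda|\xi|^2\log(|\zeta|/|\xi|)\le C\lambda|\zeta|^2$. The case $|\zeta|\le|\xi|$ is symmetric. So for small $\lambda$ we have $g_v\ge-\frac\eps4(|\xi|^2+|\zeta|^2)$ on a neighborhood of $\OO$ which does not depend on $\lambda$. Moreover $v\to u$ uniformly as $\lambda\to0$.

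For the cost $c+\eps\Phi$, the function $w=v-\frac\eps2\Phi$ has defect $g_v+\frac\eps2(\Phi(x)+\Phi(y))$. By the above and by compactness, $w$ satisfies \eqref{nondeg} for small $\lambda$ and some $\kappa>0$. It is continuous, and smooth near $O$. Choose $a>0$ small, and a smooth function which equals $w$ on the $a$-neighborhood of $O$ and is within $\kappa a^2/4$ of $w$ everywhere. It satisfies \eqref{nondeg} with $\kappa/2$.
\end{proof}

\begin{pr}\label{openness}
If $c$ satisfies {\rm(R)} and is nondegenerate, then $c+W$ is nondegenerate for every $W\in C^\infty(M\times M)$ of small enough $C^2$ norm.
\end{pr}

\begin{proof}
Let $g$ be the left-hand side of \eqref{nondeg}, and let $G=g+W$. The function $g$ is $C^2$ near $\OO$, with positive definite Hessian on $\OO$. So the function $\sum_{i\in\Z/m\Z}G(z_i,z_{i+1})$ has a local minimum $O'=(x_i')$, which tends to $O$ as $W\to0$. Let $b$ be the mean of $G$ on $\widehat{O'}$. We can choose a smooth function $w$ such that
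$$w(x'_{i+1})-w(x_i')=G(x_i',x'_{i+1})-b,\qquad d_{x_i'}w=\partial_yG(x'_{i-1},x'_i)=-\partial_xG(x_i',x'_{i+1}).$$
These data tend to $0$ with $W$, so $w$ can be taken $C^2$-small.

The function $G-b+w(x)-w(y)$ vanishes on $\widehat{O'}$ together with its differential. It is $C^2$-close to $g$ near $\OO$, and uniformly close to $g$ everywhere. It is therefore at least $\kappa'd(\cdot,\widehat{O'})^2$ for some $\kappa'>0$. Hence $\alpha(c+W)=\alpha(c)-b$, and $u+w$ satisfies \eqref{nondeg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The hypotheses are unchanged when an element of $\PP$ is added to $c$. Openness is therefore Proposition \ref{openness}. Density follows from Theorem \ref{closing} and Proposition \ref{smoothing}, applied with small $\eps$.
\end{proof}

\begin{rem}\rm
By \eqref{nondeg}, the second variation along $O$ is bounded from below by a positive multiple of the squared $\ell^2$ norm. The last computation in the proof of Lemma \ref{coal} then shows that there is no non-zero bounded Jacobi field. So when $c$ generates a twist map, the periodic orbit given by Theorem \ref{main} is hyperbolic.
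\end{rem}

\section{Application: non-compact manifolds}\label{open}

We now prove Theorem \ref{noncompact}. By \cite{Za12}, there is a continuous strict critical subsolution $u$; let $g$ be its defect. Recall also that the critical value is the least $a$ such that $\sum(c+a)\ge0$ on all closed chains.

By \ref{unifb}, subsolutions grow at most linearly. By \ref{unif}, it follows that $g(x,y)$ and $g(y,x)$ tend to $+\infty$ as $y\to\infty$, locally uniformly in $x$. If the Aubry set is empty, the function $x\mapsto\inf_y\min(g(x,y),g(y,x))$ is therefore continuous and positive. Any smooth function which differs from $u$ by less than a third of it is a strict critical subsolution, and we take $V=0$. (This case is also contained in \cite{BZ}.)

\paragraph{Localization.}
Otherwise, let $p$ be in the projected Aubry set. Let $V_1\ge0$ be a small smooth function with compact support $L$, such that $V_1(p)>0$, and set $c_1(x,y)=c(x,y)-V_1(x)$. Then $\alpha(c_1)=\alpha(c)+3\kappa$ with $\kappa>0$. Indeed, a critical subsolution of $c_1$ would otherwise be a critical subsolution of $c$ which is strict at every pair $(p,y)$.

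Let $|V|\le\kappa$ and $|a-\alpha(c_1)|\le\kappa$. Give each step the weight $c_1(x,y)+V(x)+a$. A step starting outside $L$ weighs at least $\kappa+u(y)-u(x)$. So closed chains avoiding $L$ have positive weight.

Call \emph{excursion} a chain whose endpoints, and no other points, lie in $L$. An excursion with $j$ steps weighs at least $j\kappa-C$, while a single step between two points of $L$ weighs at most $C$. Using \ref{unif}, we find a compact set $L_1\supset L$, independent of $V$ and $a$, such that any excursion leaving $L_1$ is heavier than the single step with the same endpoints. Consequently:
\begin{itemize}
\item[$(*)$] a closed chain which is not contained in $L_1$ either has positive weight, or is strictly heavier than a closed chain contained in $L_1$.
\end{itemize}
Taking $V=0$, we see that the restriction of $c_1$ to $L_1\times L_1$ has critical value $\alpha(c_1)$. So that of $c_1+V$ is within $\kappa$ of $\alpha(c_1)$. By $(*)$, the cost $c_1+V$ has the same critical value, and the same closed chains of zero action, as its restriction to $L_1\times L_1$.

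\paragraph{Reduction to a compact manifold.}
Choose compactly supported smooth functions $\chi,\psi:M\to[0,1]$, with $\chi=1$ near $L_1$ and $\psi=1$ near $\supp\chi$. Let $M'$ be the double of a smooth compact connected domain containing $\supp\psi$ in its interior. Extend $\chi$ and $\psi$ by $0$. For a large constant $B$, define on $M'\times M'$ the semi-concave cost
$$c'(x,y)=\psi(x)\psi(y)\,c_1(x,y)+B\big(2-\chi(x)-\chi(y)\big).$$

The interior points of a minimizing chain of $c'$ lie in $\supp\chi$. Near $\supp\chi\times\supp\chi$, the cost $c'$ differs from $c$ by smooth functions of one variable. So Lemma \ref{regular} holds for $c'$. Sections \ref{chains} and \ref{periodic} use (R) and (T) only through that lemma. Hence Theorem \ref{closing} gives an arbitrarily small potential $V$ on $M'$ such that $c'+V$ has a closed chain of zero action.

Property $(*)$ also holds for $c'+V$. Indeed, a step with both ends in $\supp\chi$ weighs at least as much as for $c_1+\psi V$, with equality on $L_1\times L_1$. Any other step weighs at least $B/2+(\psi u)(y)-(\psi u)(x)$. So $c'+V$ and $c_1+\psi V$ have the same closed chains of zero action. In particular, the cost $c_1+\psi V$ on $M$ has one.

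We conclude as in Proposition \ref{smoothing}, with a function $\Phi$ which decreases fast enough at infinity for $\eps\Phi$ to be small in the Whitney topology. The gluing takes place in a compact set, and the growth of the defect at infinity replaces the compactness of $M\times M$. The last approximation is made in the Whitney $C^0$ topology, as in the case of an empty Aubry set. We obtain a $C^\infty$ critical subsolution of $c-V_1+\psi V+\eps\Phi$ whose defect vanishes exactly on the pairs of one periodic orbit. \qed

\end{document}
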